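\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\Ap{\operatorname{Ap}}
\def\Der{\operatorname{Der}}
\def\supp{\operatorname{supp}}
\def\spec{\operatorname{Spec}}
\def\id{\mathrm{id}}
\def\m{\mathfrak{m}}
\def\a{\mathfrak{a}}
\def\bb{\mathfrak{b}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\cR{\mathcal{R}}

\begin{document}
\title{On generic curve singularities with singular branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

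\begin{abstract}
We construct irreducible curve singularities all of whose deformations are equisingular. This disproves the conjecture of Stevens that a generic curve singularity has only smooth branches. Part of the proof is phrased in terms of $I$-Ulrich ideals and their conductors.
\end{abstract}
\keywords{generic singularities, monomial curves, equisingular deformations, $I$-Ulrich modules, conductors, numerical semigroups.}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A natural way to study a singular curve is to deform it into a simpler one. Plane curve singularities can be smoothed, and so can complete intersections and space curves. The first curves that cannot be smoothed were found by Mumford \cite{Mu}, and more were given by Pinkham \cite{Pi}, Buchweitz \cite{Bu2} and Greuel \cite{Gr}. The base of the versal deformation of a reduced curve singularity can therefore have irreducible components over which every fibre is singular. Following Stevens \cite{St}, call a singularity \emph{generic} if it occurs on the general fibre over such a component. These are the singularities at which the process of simplification stops. What can they look like?

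The known generic curve singularities are unions of smooth branches. For instance, Stevens exhibits ten lines through the origin of $\mathbb A^6$ that admit only equisingular deformations. Irreducible curves that are not smoothable tend to break apart: Buchweitz's monomial curve, with semigroup $\langle 13,\dots,18,20,22,23\rangle$, deforms into thirteen lines. After examining the known classes of examples, Stevens proposed the following.

\begin{conj}[Stevens \cite{St}]
A generic curve singularity has only smooth branches.
\end{conj}

More recently, Eisenbud and Schreyer \cite{ES} found monomial curves, such as the one with semigroup $\langle 6,9,13,16\rangle$, that keep a singular point in every graded deformation. Their argument does not control the branches through that point. To our knowledge, no singular branch was known to survive in every deformation of a curve.

We show that the conjecture fails, and that it does so already for curves with one branch. Part of the argument is phrased in the language of $I$-Ulrich modules of Dao, Maitra and Sridhar \cite{DMS}. Over a one-dimensional Cohen--Macaulay local ring $R$, these are the maximal Cohen--Macaulay modules over the blow-up $B(I)$, and every $I$-Ulrich ideal lies in the conductor $R:B(I)$. We build a monomial curve out of many arithmetic progressions, which give Ulrich ideals with different blow-ups. Its equations then come in families, each of which spans an Ulrich ideal. A deformation that lowers degrees must either preserve some equation in such a family, or move the whole Ulrich ideal into the corresponding conductor. We compute enough of the conductor to exclude the second possibility for so many families that only trivial deformations remain.

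Let $k$ be an algebraically closed field of characteristic zero. Section \ref{sec:semigroups} recalls how the graded pieces of the space $T^1$ of first order deformations of a monomial curve are read off from its semigroup. Section \ref{sec:primes} contains the Diophantine input, which concerns linear relations among randomly chosen primes. In Section \ref{sec:ulrich} we introduce the curves and study their Ulrich ideals, see Proposition \ref{conductor}.

The remaining sections give the applications. In Section \ref{sec:negative} we prove that our curves have no deformations of negative degree.

\begin{theoremx}[Proposition \ref{general} and Theorem \ref{main}]\label{tA}
For every sufficiently large integer $n$ there are primes $p_1,\dots,p_{108}$ between $n^{46}$ and $\frac{25}{24}n^{46}$ such that the numerical semigroup
\[
S=\langle\, yp_j \mid n\le y<2n,\ 1\le j\le 108\,\rangle
\]
satisfies $T^1(k[S])_i=0$ for all $i<0$. The proportion of $108$-tuples of primes in this range that have this property tends to $1$ as $n\to\infty$.
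\end{theoremx}

In Section \ref{sec:generic} we pass from first order deformations to arbitrary ones. The link between positive degree and equisingularity goes back to Pinkham \cite{Pi} and Teissier \cite{Te}. We include a direct proof of the form we need.

\begin{theoremx}[Theorem \ref{equising} and Corollary \ref{stevens}]\label{tB}
Let $S$ be as in Theorem \ref{tA}. In any deformation of $k[[S]]$, every fibre has exactly one singular point, and this point is a single branch with value semigroup $S$. Hence there are irreducible generic curve singularities of arbitrarily large multiplicity, and Stevens's conjecture is false.
\end{theoremx}

Section \ref{sec:further} gives two consequences for projective curves. Let $C_S$ be the projective rational curve whose only singularity is $k[[S]]$.

\begin{theoremx}[Corollaries \ref{projective} and \ref{unique}]\label{tC}
Let $S$ be as in Theorem \ref{tA}.
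\begin{enumerate}
\item Every curve that specializes to $C_S$ in a flat projective family is rational and has exactly one singular point, which is a branch with value semigroup $S$.
\item Up to isomorphism, $C_S$ is the only integral projective curve with a smooth point at which the semigroup of pole orders is $S$.
\end{enumerate}
\end{theoremx}

The last section also contains some examples and questions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries I: numerical semigroups}\label{sec:semigroups}

Throughout the paper, $k$ is an algebraically closed field of characteristic zero. In this section $S$ is any numerical semigroup. We write $k[S]\subseteq k[t]$ for its semigroup ring, graded by $\deg t=1$, and $k[[S]]\subseteq k[[t]]$ for the completion.

\begin{dfn}\label{defrigid}
For an integer $l\ge1$, the \emph{Ap\'ery set} of $l$ is
\[
\Ap(S,l)=\{s\in S\mid s-l\notin S\}.
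\]
We do not require that $l\in S$. A function $\varphi:\Ap(S,l)\to k$ is \emph{additive} if
\[
\varphi(s+s')=\varphi(s)+\varphi(s')\quad\text{whenever } s,s'\in S \text{ and } s+s'\in\Ap(S,l).
\]
It is \emph{linear} if $\varphi(s)=\lambda s$ for some $\lambda\in k$. We call $S$ \emph{negatively rigid} if, for every $l\ge1$, every additive function on $\Ap(S,l)$ is linear.
\end{dfn}

\begin{rem}\label{summands}
If $s,s'\in S$ and $s-l\in S$, then $s+s'-l\in S$. So whenever a sum of elements of $S$ lies in $\Ap(S,l)$, each summand lies in $\Ap(S,l)$, and the definition above makes sense. In particular, an additive function is determined by its values on those generators of $S$ that lie in $\Ap(S,l)$. Note also that $0\in\Ap(S,l)$.
\end{rem}

The terminology is explained by the next lemma, which is a reformulation of Buchweitz's description of $T^1$ \cite[Theorem 2.2.1]{Bu}.

\begin{lem}\label{T1}
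For $l\ge1$, the space $T^1(k[S])_{-l}$ is the quotient of the space of additive functions on $\Ap(S,l)$ by the linear ones. Thus $S$ is negatively rigid if and only if $T^1(k[S])_i=0$ for all $i<0$.
\end{lem}

\begin{proof}
Put $G=k[S]$ and $L=k[t,t^{-1}]$. As $L$ is a smooth localization of $G$, we have $T^1(G,L)=0$. So $T^1(G)$ is the cokernel of $\Der_k(G,L)\to\Der_k(G,L/G)$. A $k$-linear map $G\to L/G$ of degree $-l$ sends $t^s$ to $\varphi(s)t^{s-l}$ for $s\in\Ap(S,l)$, and sends the other monomials to zero. The Leibniz rule for $t^st^{s'}$ says that $\varphi(s+s')=\varphi(s)+\varphi(s')$ if $s+s'\in\Ap(S,l)$, and is automatic otherwise. The derivations $G\to L$ of degree $-l$ are the multiples of $t^{1-l}\frac{d}{dt}$, and these give the linear functions.
\end{proof}

Arithmetic progressions in $S$ are the simplest source of linearity.

\begin{lem}\label{progression}
Let $n,p\ge1$ be integers such that $yp\in S$ for all $y\ge n$. Suppose that $4np\in\Ap(S,l)$, and let $\varphi$ be additive on $\Ap(S,l)$. Then there is $\lambda\in k$ such that $\varphi(yp)=\lambda yp$ for all $y\ge n$ with $yp\in\Ap(S,l)$.
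\end{lem}

\begin{proof}
For $n\le y\le 3n$ we have $4np=yp+(4n-y)p$, so $yp\in\Ap(S,l)$ by Remark \ref{summands}. Put $f(y)=\varphi(yp)$ and $\delta=f(n+1)-f(n)$. For $n\le y<2n$ we have
\[
f(n)+f(y+1)=f(n+y+1)=f(n+1)+f(y).
\]
Hence $f(y)=f(n)+(y-n)\delta$ for $n\le y\le 2n$. Since $f(2n)=2f(n)$, we get $f(n)=n\delta$, and so $f(y)=y\delta$ in this range. Every integer $y\ge n$ is a sum of integers in $[n,2n)$, so $\lambda=\delta/p$ works.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries II: relations among primes}\label{sec:primes}

From here to the end of Section \ref{sec:negative} we fix the constants
\[
h=24,\qquad H=30,\qquad r=2h+2H=108.
\]
The letter $n$ denotes a sufficiently large integer, and all implied constants are absolute. Put
\[
N=n^{46},\qquad U=nN,\qquad \rho=n^{0.99}.
\]
We consider tuples $p=(p_1,\dots,p_r)$ of primes in the interval $[N,(1+\frac1h)N]$. For $u\in\RR^r$ we write $\|u\|=\max_j|u_j|$, and we call $u\cdot p=\sum_j u_jp_j$ the \emph{value} of $u$. For $P\subseteq\{1,\dots,r\}$, we regard $\RR^P$ as a subspace of $\RR^r$ and write $u_P$ for the projection of $u$ to it.

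\begin{dfn}\label{defgeneral}
A vector $u\in\ZZ^r$ is \emph{short} if it has at most $H$ nonzero entries and $\|u\|\le Hn$. The tuple $p$ is \emph{general} if the following hold.
\begin{enumerate}[(G1)]
\item The primes $p_j$ are distinct.
\item Any three short vectors with the same value lie on an affine line.
\item For each set $T$ of $2h$ indices, there are $2h-1$ linearly independent vectors $z\in\ZZ^T$ with $z\cdot p=0$ and $\|z\|\le\rho$.
\end{enumerate}
\end{dfn}

So relations among $2h$ of the primes are plentiful, while it never happens that three essentially different short vectors share a value. A routine first moment argument shows that these demands are compatible.

\begin{prop}\label{general}
Choose $p_1,\dots,p_r$ independently and uniformly among the primes in $[N,(1+\frac1h)N]$. The probability that $p$ is general tends to $1$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $\pi$ be the number of primes in the interval. By the prime number theorem, $1/\pi=O(N^{-1}\log N)$. Condition (G1) fails with probability at most $r^2/\pi$.

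There are $O(n^{30})$ short vectors, hence $O(n^{90})$ triples of them. If $u,u',u''$ do not lie on a line, then $(u-u')\cdot p=(u-u'')\cdot p=0$ are two independent linear equations. Choose two columns of this system with nonzero determinant, and fix the other $r-2$ primes. At most one choice of the remaining two primes solves the system, so it holds with probability at most $\pi^{-2}$. Thus (G2) fails with probability $O(n^{90-92}\log^2n)$.

For (G3) it suffices to treat one set $T$. Pick $i\in T$ and put $T'=T\setminus\{i\}$, so that $|T'|=47$. Consider the lattice
\[
L=\{z\in\ZZ^{T'}\mid z\cdot p\equiv0 \pmod{p_i}\},
\]
which has index at most $p_i\le 2N$ in $\ZZ^{T'}$. Put $\beta=(N/\log^2N)^{1/47}$. Let $z\in\ZZ^{T'}$ be nonzero with $\|z\|\le\beta$. Some entry $z_j$ is then invertible modulo $p_i$. Once the primes other than $p_j$ are fixed, the condition $z\in L$ determines $p_j$ modulo $p_i$. It therefore determines $p_j$, since our interval has length less than $p_i$. So $z\in L$ with probability at most $1/\pi$. There are $O(N/\log^2N)$ such vectors $z$. Hence, with probability $1-O(1/\log N)$, none of them lies in $L$.

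Suppose this is the case, and let $\mu_1\le\dots\le\mu_{47}$ be the successive minima of $L$ for the norm $\|\cdot\|$. Minkowski's second theorem \cite[Chapter VIII]{Ca} gives $\mu_1\cdots\mu_{47}\le 2N$. Since $\mu_1\ge\beta$,
\[
\mu_{47}\le 2N\beta^{-46}=O(n^{46/47}\log^2n)=o(\rho).
\]
Each $z\in L$ extends to a vector of value zero in $\ZZ^T$ by setting $z_i=-(z\cdot p)/p_i$, and this multiplies the norm by at most $94$. So (G3) holds for $T$.
\end{proof}

For the rest of this section we fix a general tuple $p$. Condition (G2) allows us to find indices that have nothing to do with a given integer.

\begin{lem}\label{avoid}
For every integer $l$ there is a set $T$ of $2h$ indices such that $u_T=0$ for each short vector $u$ of value $l$.
\end{lem}

\begin{proof}
If there are at least two short vectors of value $l$, then by (G2) all of them lie on the line through two of them. So in any case the union of their supports has at most $2H$ elements, and $r-2H=2h$.
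\end{proof}

We say that such a set $T$ \emph{avoids} $l$. Next we use (G3) to produce equations with coefficients in a prescribed range.

\begin{dfn}\label{defrelation}
Let $P$ and $P'$ be disjoint sets of $h$ indices each, and let $T=P\cup P'$. Put
\[
\Lambda=\{b\in\ZZ^T\mid b_P\cdot p=b_{P'}\cdot p\},
\]
a lattice of rank $2h-1$.
\begin{enumerate}
\item A \emph{step} is a vector $b\in\Lambda$ such that $b_j>0$ for all $j\in T$, and such that its \emph{length} $d=b_P\cdot p$ satisfies $2^rd\le U/2$.
\item For an integer $a\ge0$, a \emph{relation for $a$} is a vector $c\in\ZZ^T$ such that $c_j\ge n$ for all $j\in T$, and
\[
a+c_P\cdot p=c_{P'}\cdot p<(H-\tfrac12)U.
\]
The number $c_{P'}\cdot p$ is the \emph{degree} of the relation.
\end{enumerate}
\end{dfn}

\begin{lem}\label{existence}
With notation as in Definition \ref{defrelation}, the following hold.
\begin{enumerate}
\item Every integer $a$ with $0\le a\le 3U$ has a relation.
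\item Put $q=2^{r+2}H$. The steps $b$ for which $qb$ is a relation for $0$ span $\Lambda\otimes\QQ$.
\end{enumerate}
\end{lem}

\begin{proof}
Changing the signs of the entries indexed by $P'$ in (G3), we get linearly independent vectors $z_1,\dots,z_{2h-1}\in\Lambda$ of norm at most $\rho$. By (G1), the equation $a+c_P\cdot p=c_{P'}\cdot p$ has a solution in $\ZZ^T$. Any real solution differs from it by a real combination of the $z_i$. Rounding the coefficients, we see that every real solution is within distance $h\rho$ of an integer solution.

For $0\le a\le 3U$, define a real solution $\xi=\xi(a)$ by
\[
\xi_j=\frac{29U-a}{\sum_{i\in P}p_i}\quad(j\in P),\qquad
\xi_j=\frac{29U}{\sum_{i\in P'}p_i}\quad(j\in P').
\]
Both denominators are at most $25N$, so $\xi_j\ge\frac{26}{25}n$ for all $j\in T$. Also $\xi_{P'}\cdot p=29U=(H-1)U$. Since $\rho=o(n)$, any integer solution within distance $O(\rho)$ of $\xi(a)$ is a relation for $a$. This proves (1).

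For (2), choose $b_0\in\Lambda$ within distance $h\rho$ of $\xi(0)/q$. The vectors $b_0$ and $b_0+z_1,\dots,b_0+z_{2h-1}$ span $\Lambda\otimes\QQ$. Let $b$ be any of them. Then $\|qb-\xi(0)\|\le q(h+1)\rho$, so $qb$ is a relation for $0$. In particular $b$ has positive entries on $T$, and $d=b_P\cdot p$ satisfies $qd<HU$. So $2^rd<U/4$, and $b$ is a step.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ulrich ideals and their conductors}\label{sec:ulrich}

Let $(R,\m)$ be a one-dimensional Cohen--Macaulay local ring and let $I$ be an $\m$-primary ideal. A maximal Cohen--Macaulay module $M$ is \emph{$I$-Ulrich} if the length of $M/IM$ equals the multiplicity of $M$ with respect to $I$. The ideal $I$ is itself $I$-Ulrich precisely when it is stable in the sense of Lipman \cite{Li}. Write $B(I)=\bigcup_i(I^i:I^i)$ for the blow-up of $I$. We use the following facts.

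\begin{thm}[{\cite[Proposition 4.5 and Corollary 4.17]{DMS}}]\label{dms}
Suppose that $x$ is a principal reduction of $I$, and let $M$ be a maximal Cohen--Macaulay $R$-module. Then $M$ is $I$-Ulrich if and only if $IM=xM$, if and only if $M$ is a module over $B(I)$. The $I$-Ulrich ideals of $R$ form a lattice whose largest element is the conductor $R:B(I)$.
\end{thm}

Now let $R=k[[S]]$ for a numerical semigroup $S$. For an integer $d\ge1$, put
\[
B_d=R[t^d],\qquad \bb_d=R:B_d.
\]
If $x$ is a sufficiently high power of $t^d$, then $J=xB_d$ is a proper ideal of $R$ with $J^2=xJ$ and $B(J)=B_d$. So the $J$-Ulrich ideals are the ideals $M$ with $t^dM\subseteq M$. We call them \emph{$d$-Ulrich}. By Theorem \ref{dms}, the largest one is $\bb_d$. Explicitly, $t^\sigma\in\bb_d$ if and only if $\sigma+yd\in S$ for all $y\ge0$.

The following observation connects conductors with Ap\'ery sets.

\begin{lem}\label{dichotomy}
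Suppose that $t^s\in\bb_d$, and let $l\ge1$. Then either $s+yd\in\Ap(S,l)$ for some $y\ge0$, or $t^{s-l}\in\bb_d$.
\end{lem}

\begin{proof}
If the first alternative fails, then $t^{-l}$ carries the $d$-Ulrich ideal $t^sB_d$ into $R$. The image is again $d$-Ulrich, so it lies in $\bb_d$.
\end{proof}

From here to the end of Section \ref{sec:negative}, $p$ is a general tuple and
\begin{equation}\label{defS}
S=\langle\, yp_j\mid n\le y<2n,\ 1\le j\le r\,\rangle,\qquad R=k[[S]].
\end{equation}
This is a numerical semigroup by (G1). Its generators lie in $[U,3U]$. If we put $O=\{0\}\cup\{y\in\ZZ\mid y\ge n\}$, then $S$ is the set of values of the vectors in $O^r$.

\begin{rem}\label{small}
Each nonzero entry of a vector $v\in O^r$ contributes at least $U$ to its value. So if $v\cdot p<HU$, then $v$ has at most $H-1$ nonzero entries, and they are all less than $Hn$.
\end{rem}

For each $j$, the ideal $I_j=t^{np_j}B_{p_j}$ of $R$ is stable, with blow-up $B_{p_j}$. For a set $P$ of indices put $I_P=\prod_{j\in P}I_j$. Then
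\begin{equation}\label{IP}
t^\sigma\in I_P\iff \sigma=v\cdot p\ \text{ for some } v\in O^r \text{ with } P\subseteq\supp v.
\end{equation}
The ideal $I_P$ is $I_j$-Ulrich for every $j\in P$. It is therefore $d$-Ulrich whenever $d$ is a sum of primes $p_j$ with $j\in P$, repetitions allowed.

If $d$ is the length of a step for $(P,P')$, then both $I_P$ and $I_{P'}$ are $d$-Ulrich, so both lie in $\bb_d$. The key point is that in low degrees, and up to a small shift, the conductor contains no other monomials.

\begin{prop}\label{conductor}
Let $b$ be a step for $(P,P')$, of length $d$. Suppose that $t^\sigma\in\bb_d$ and $\sigma<(H-\frac12)U$. Then $t^{\sigma+2^rd}$ lies in $I_P$ or in $I_{P'}$.
\end{prop}

\begin{proof}
For $0\le y\le 2^r$, the number $\sigma+yd$ lies in $S$ and is less than $HU$. Write it as $v(y)\cdot p$ with $v(y)\in O^r$. There are only $2^r$ possible supports, so there are $y<y'$ in this range such that $v(y)$ and $v(y')$ have the same support $K$. Consider the three vectors
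\[
w=v(y')-v(y),\qquad (y'-y)b_P,\qquad (y'-y)b_{P'}.
\]
Each has value $(y'-y)d$. The first is short by Remark \ref{small}. The other two are short because they have $h$ nonzero entries, each at most $2^rd/N\le n/2$. They are also distinct. By (G2),
\[
w=\mu\,(y'-y)b_P+(1-\mu)(y'-y)b_{P'}
\]
for some $\mu\in\QQ$. The support of $w$ lies in $K$. It contains $P$ if $\mu\ne0$, and it contains $P'$ if $\mu\ne1$. So $t^{\sigma+yd}$ lies in $I_P$ or in $I_{P'}$, by \eqref{IP}. Both ideals are $d$-Ulrich, so we may multiply by $t^{(2^r-y)d}$.
\end{proof}

A relation $c$ and a step $b$ give a family of equations, with exponent vectors $c+yb$ for $y\ge0$. We now show that some member of the family has its degree in the Ap\'ery set.

\begin{prop}\label{survival}
Let $l\ge1$, and suppose that $T=P\cup P'$ avoids $l$. Let $a\in\Ap(S,l)$ be either $0$ or a generator $y_0p_i$ with $n\le y_0<2n$ and $i\notin T$. Let $c$ be a relation for $a$ of degree $s$, and let $b$ be a step of length $d$. Then $s+yd\in\Ap(S,l)$ for some $y\ge0$.
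\end{prop}

\begin{proof}
We have $t^s\in I_{P'}\subseteq\bb_d$. Suppose that the conclusion fails. Then $t^{s-l}\in\bb_d$ by Lemma \ref{dichotomy}. Put $c'=c+2^rb$ and $s'=s+2^rd$, so that
\[
s'=a+c'_P\cdot p=c'_{P'}\cdot p<HU.
\]
In particular, the entries of $c'$ are less than $Hn$. By Proposition \ref{conductor} and \eqref{IP}, we have $s'-l=v\cdot p$ for some $v\in O^r$ whose support contains $P$ or $P'$. By Remark \ref{small}, $v$ has at most $H-1$ nonzero entries, all less than $Hn$.

Suppose first that $P\subseteq\supp v$. Let $\alpha=0$ if $a=0$, and otherwise let $\alpha$ be the vector whose only nonzero entry is $y_0$, in position $i$. The vector $u=\alpha+c'_P-v$ is short and has value $l$. Since $T$ avoids $l$, we get $u_T=0$, and so $v_P=c'_P$. Therefore
\[
a-l=(v-c'_P)\cdot p=\sum_{j\notin P}v_jp_j\in S.
\]
This contradicts $a\in\Ap(S,l)$.

Suppose next that $P'\subseteq\supp v$. Now $u=c'_{P'}-v$ is short and has value $l$. As before, $v_{P'}=c'_{P'}$. Hence $l=-\sum_{j\notin P'}v_jp_j\le0$, again a contradiction.
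\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications: Vanishing in negative degrees}\label{sec:negative}

In this section we keep the notation of Sections \ref{sec:primes} and \ref{sec:ulrich}. Together with Lemma \ref{T1} and Proposition \ref{general}, the next result proves Theorem \ref{tA}.

\begin{thm}\label{main}
If $n$ is sufficiently large and $p$ is general, then the semigroup $S$ in \eqref{defS} is negatively rigid.
\end{thm}

\begin{proof}
Let $l\ge1$ and let $\varphi$ be additive on $\Ap(S,l)$. By Lemma \ref{avoid}, there is a set $T$ of $2h$ indices that avoids $l$. Split it into two sets $P$ and $P'$ of size $h$.

We first show that $\varphi$ is linear on each progression indexed by $T$. Let $j\in T$, and suppose that $4np_j-l=v\cdot p$ with $v\in O^r$. Since $4np_j<5U$, the vector $v$ has at most four nonzero entries, all less than $5n$. Let $u$ be obtained from $-v$ by adding $4n$ to the $j$th entry. Then $u$ is short and has value $l$, so $u_j=0$. All other entries of $u$ are at most $0$, so $l\le0$, which is absurd. Hence $4np_j\in\Ap(S,l)$. By Lemma \ref{progression}, there is $\lambda_j\in k$ such that
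\begin{equation}\label{slopes}
\varphi(yp_j)=\lambda_j\,yp_j\qquad\text{whenever } y\ge n \text{ and } yp_j\in\Ap(S,l).
\end{equation}

Next we show that the $\lambda_j$ are all equal. Let $b$ be a step, of length $d$, such that $qb$ is a relation for $0$. By Proposition \ref{survival} with $a=0$, there is an integer $y\ge q$ with $yd\in\Ap(S,l)$. We have
\[
yd=\sum_{j\in P}(yb_j)p_j=\sum_{j\in P'}(yb_j)p_j,
\]
and $yb_j\ge n$ for all $j\in T$. Evaluate $\varphi$ on both sums, using Remark \ref{summands} and \eqref{slopes}, and divide by $y$. This gives
\[
\sum_{j\in P}\lambda_jp_jb_j-\sum_{j\in P'}\lambda_jp_jb_j=0.
\]
By Lemma \ref{existence}(2), these vectors $b$ span the hyperplane of $k^T$ defined by the linear form $\sum_{j\in P}p_jb_j-\sum_{j\in P'}p_jb_j$. The two forms are therefore proportional. So there is $\lambda\in k$ with $\lambda_j=\lambda$ for all $j\in T$.

Finally, let $a=y_0p_i$ be a generator of $S$ with $i\notin T$ and $a\in\Ap(S,l)$. By Lemma \ref{existence}, there are a relation $c$ for $a$ and a step $b$. By Proposition \ref{survival}, there is $y\ge0$ such that
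\[
a+\sum_{j\in P}(c_j+yb_j)p_j=\sum_{j\in P'}(c_j+yb_j)p_j\in\Ap(S,l).
\]
Apply $\varphi$ to both sides. On each summand other than $a$, it is multiplication by $\lambda$. Hence $\varphi(a)=\lambda a$.

We have shown that $\varphi(a)=\lambda a$ for every generator $a$ that lies in $\Ap(S,l)$. By Remark \ref{summands}, $\varphi$ is linear.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications: Generic singularities}\label{sec:generic}

In this section $S$ is any negatively rigid numerical semigroup, $e$ is its least positive element, and $R=k[[S]]$. Let $(A,\m_A)$ be a complete Noetherian local $k$-algebra with residue field $k$. By a \emph{deformation} of $R$ over $A$ we mean a complete Noetherian local $A$-algebra $\cR$, flat over $A$, together with an isomorphism $\cR/\m_A\cR\cong R$.

\begin{thm}\label{equising}
Let $\cR$ be a deformation of $R$ over $A$. There are power series
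\[
f_s\in t^s+t^{s+1}A[[t]]\qquad(s\in S),
\]
with $f_s\equiv t^s$ modulo $\m_A$, such that $\cR$ is isomorphic to the $A$-subalgebra of $A[[t]]$ consisting of all sums $\sum_{s\in S}a_sf_s$ with $a_s\in A$.
\end{thm}

\begin{proof}
Put $W=\Ap(S,e)$. Then $R$ is a free $k[[t^e]]$-module with basis $\{t^w\}_{w\in W}$. Choose any lifts $x\in\cR$ of $t^e$ and $g_w\in\cR$ of $t^w$, with $g_0=1$. By flatness, $\cR$ is a free $A[[x]]$-module with basis $\{g_w\}_{w\in W}$. For $s=w+ie$ put $g_s=x^ig_w$. Every element of $\cR$ is then uniquely of the form $\sum_{s\in S}a_sg_s$.

It is enough to find such lifts, together with a continuous $A$-algebra map $\iota:\cR\to A[[t]]$ that lifts the inclusion $R\subseteq k[[t]]$, such that
\begin{equation}\label{standard}
\iota(x)\in t^e+t^{e+1}A[[t]],\qquad \iota(g_w)\in t^w+t^{w+1}A[[t]]\quad(w\in W).
\end{equation}
Indeed, we can then take $f_s=\iota(g_s)$, and $\iota$ is injective because the $f_s$ have distinct leading terms. We will show that such data lift along small extensions of Artinian rings. The theorem then follows by induction and passage to the limit.

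So let $A$ be Artinian, let $0\ne\varepsilon\in\m_A$ satisfy $\varepsilon\m_A=0$, and suppose that we are given $x',g'_w,\iota'$ as above over $A'=A/\varepsilon A$. Lift $x'$ and the $g_w'$ to $x$ and $g_w$ in $\cR$, and lift $\iota'(x')$ to a series $X\in t^e+t^{e+1}A[[t]]$. Make $A((t))$ an $A((x))$-algebra by $x\mapsto X$. The finite free $A((x))$-algebra $\cR[1/x]$ is \'etale, because modulo nilpotents it is the separable extension $k((t))$ of $k((t^e))$. Hence $\iota'$ lifts to a map of $A((x))$-algebras $\iota:\cR[1/x]\to A((t))$. For $s\in S$ we can write
\[
\iota(g_s)=f_s+\varepsilon\theta_s,\qquad f_s\in t^s+t^{s+1}A[[t]],\qquad \theta_s=\sum_{l\ge0}\varphi_l(s)\,t^{s-l},
\]
with $\varphi_l(s)\in k$ and $f_s\equiv t^s$ modulo $\m_A$. Since $\theta_{s+e}=t^e\theta_s$, only finitely many of the functions $\varphi_l$ are nonzero.

We claim that $\varphi_l$ is additive on $\Ap(S,l)$ for each $l\ge1$. Let $s,s'\in S$, and write $g_sg_{s'}=\sum_{u\in S}a_ug_u$. Reducing modulo $\m_A$, we see that $a_{s+s'}\equiv1$ and that $a_u\in\m_A$ for $u\ne s+s'$. Applying $\iota'$ and comparing orders, we see that $a_u\in\varepsilon A$ for $u<s+s'$. So applying $\iota$ gives
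\[
f_sf_{s'}+\varepsilon\bigl(t^s\theta_{s'}+t^{s'}\theta_s\bigr)
=\sum_{u<s+s'}a_ut^u+\sum_{u\ge s+s'}a_uf_u+\varepsilon\theta_{s+s'},
\]
where both sums run over $u\in S$. If $s+s'\in\Ap(S,l)$, then $s+s'-l\notin S$. Comparing the coefficients of $t^{s+s'-l}$ gives $\varphi_l(s)+\varphi_l(s')=\varphi_l(s+s')$, as claimed.

Since $S$ is negatively rigid, there are $\lambda_l\in k$, almost all zero, such that $\varphi_l(s)=\lambda_ls$ for $l\ge1$ and $s\in\Ap(S,l)$. Put $D=\sum_{l\ge1}\lambda_lt^{1-l}\frac{d}{dt}$. Every exponent occurring in
\[
\eta_s=\theta_s-D(t^s)
\]
lies in $S$, so $\eta_s\in R$. Replace $\iota$ by its composite with the continuous $A$-algebra automorphism $\id-\varepsilon D$ of $A((t))$. Then $\iota(g_s)=f_s+\varepsilon\eta_s$. Finally, using the identification $\varepsilon\cR=\varepsilon R$, replace $x=g_e$ by $x-\varepsilon\eta_e$ and $g_w$ by $g_w-\varepsilon\eta_w$. Now \eqref{standard} holds, and by continuity $\iota(\cR)\subseteq A[[t]]$. None of these changes affects the data modulo $\varepsilon$.
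\end{proof}

\begin{cor}\label{stevens}
In any deformation of $R$, every fibre has a branch with value semigroup $S$ and, if $e>1$, no other singular point. In particular, for the semigroups of Theorem \ref{main}, the generic singularity over each component of the versal deformation of $R$ is a single branch of multiplicity $e\ge n^{47}$. So Stevens's conjecture is false.
\end{cor}

\begin{proof}
Identify $\cR$ with the algebra in Theorem \ref{equising}. Let $\gamma$ be an integer such that $S$ contains all integers $\ge\gamma$. Then $t^\gamma A[[t]]\subseteq\cR$, so $\cR[1/f_e]=A[[t]][1/t]$. Thus the family is smooth away from the section defined by $\a=\cR\cap tA[[t]]$.

Put $\a_i=\cR\cap t^iA[[t]]$. Then $\a^i\subseteq\a_i$, and $\a_{\gamma+ie}=f_e^{\,i}\,t^\gamma A[[t]]\subseteq\a^i$. Moreover $\cR/\a_i$ is a free $A$-module with basis $\{f_s\}_{s<i}$. So for any map from $A$ to a field $K$, the completed local ring of the fibre over $K$ at the section is
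\[
\varprojlim_i\,(\cR/\a_i)\otimes_AK=\Bigl\{\sum_{s\in S}a_s\bar f_s \Bigm| a_s\in K\Bigr\}\subseteq K[[t]],
\]
where $\bar f_s$ is the image of $f_s$. This ring has normalization $K[[t]]$ and value semigroup $S$. It is thus a single branch of multiplicity $e$.

For the last assertions, apply this to the versal deformation and to the generic points of the components of its base. For the semigroups of Theorem \ref{main} we have $e\ge U=n^{47}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further applications, examples and questions}\label{sec:further}

For a numerical semigroup $S$ with $g\ge1$ gaps, let $C_S$ be the curve obtained by adding a smooth point at infinity to $\spec k[S]$. It is an integral projective curve of arithmetic genus $g$. Our first corollary shows that the moduli stack of curves can have an irreducible component whose generic member is a rational curve with a single unibranch singular point.

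\begin{cor}\label{projective}
Let $S$ be negatively rigid. Let $\mathcal C\to\spec A$ be a flat projective family over a Noetherian local $k$-algebra $A$ with residue field $k$, and suppose that its closed fibre is $C_S$. Then every geometric fibre is an integral rational curve with exactly one singular point, and this point is a branch with value semigroup $S$.
\end{cor}

\begin{proof}
By faithful flatness we may assume that $A$ is complete. Every geometric fibre is integral \cite[12.2.4]{EGA} and has arithmetic genus $g$. The completed local ring $\cR$ of $\mathcal C$ at the singular point of $C_S$ is a deformation of $k[[S]]$. The map $\cR\to\cR/\a=A$ from the proof of Corollary \ref{stevens} defines a section of the family. Each infinitesimal neighbourhood of this section is finite over $A$, so it coincides with the corresponding $\spec\cR/\a^i$. By the same proof, every geometric fibre has a branch with value semigroup $S$ at the section. This point has $\delta$-invariant $g$. By the genus formula, the fibre is rational and has no other singular point.
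\end{proof}

A semigroup is called Weierstrass if it is the semigroup of pole orders at a point of a smooth curve. For negatively rigid semigroups, it does not help to allow singular curves, apart from the obvious one. This is in the spirit of \cite[Section 13]{Pi}, and the direct proof is short.

\begin{cor}\label{unique}
Let $S$ be negatively rigid. Let $C$ be an integral projective curve with a smooth point $Q$, and let $\Gamma$ be the coordinate ring of $C\setminus\{Q\}$. If the orders of pole at $Q$ of the nonzero elements of $\Gamma$ form the semigroup $S$, then $\Gamma\cong k[S]$ and $C\cong C_S$.
\end{cor}

\begin{proof}
Expanding at $Q$, we embed $\Gamma$ in $k((t^{-1}))$. Suppose that for some $l\ge1$ the ring $\Gamma$ has a basis
\[
f_s=t^s+\varphi(s)t^{s-l}+(\text{lower terms})\qquad(s\in S).
\]
This is certainly true for $l=1$. The element $f_sf_{s'}-f_{s+s'}$ of $\Gamma$ has degree at most $s+s'-l$, and its coefficient in that degree is $\varphi(s)+\varphi(s')-\varphi(s+s')$. This must vanish if $s+s'-l\notin S$. So $\varphi$ is additive on $\Ap(S,l)$, and $\varphi(s)=\lambda s$ there for some $\lambda\in k$. Take $t+\lambda t^{1-l}$ as the new parameter. For $s\notin\Ap(S,l)$, subtract $(\varphi(s)-\lambda s)f_{s-l}$ from $f_s$. The new basis has the same form with $l+1$ in place of $l$. The parameters converge, and each $f_s$ is changed only finitely often. In the limit $f_s=t^s$ for all $s$.
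\end{proof}

The next two examples indicate why the construction has the shape it does.

\begin{ex}
One Ulrich ideal is not enough. Let $S=\{0\}\cup\{y\mid y\ge n\}$ with $n\ge3$, so that the maximal ideal of $k[[S]]$ is stable. Then $\Ap(S,2)=\{0,n,n+1\}$. Every function that vanishes at $0$ is additive, so $T^1(k[S])_{-2}\ne0$. In the semigroup \eqref{defS}, the equations inside the progression of $p_j$ likewise say nothing about $l=2p_j$. It is the equations linking it to the other progressions that remove this deformation.
\end{ex}

\begin{ex}
It is easy to make a given finite set of gaps and equations appear in a semigroup by putting in all large integers, but this tends to destroy negative rigidity. Indeed, suppose that $S$ has a minimal generator $a\ge F+3$, where $F\ge1$ is the largest gap, and put $l=a-F$. Then $a\in\Ap(S,l)$, and $a+s\notin\Ap(S,l)$ for every nonzero $s\in S$. So the function that is $1$ at $a$ and $0$ elsewhere is additive. It is not linear, because $\Ap(S,l)$ contains the least element of $S$ in each residue class modulo $l$, and hence has at least three elements.
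\end{ex}

Our proof gives no explicit semigroup, and we have not tried to make the constants small. Several questions remain.

\begin{ques}
What are the smallest embedding dimension and the smallest multiplicity of a generic curve singularity with a singular branch? Can a cusp be a branch of a generic singularity?
\end{ques}

\begin{ques}
Is there a negatively rigid symmetric semigroup with at least one gap? More generally, does Stevens's conjecture hold for Gorenstein curves?
\end{ques}

Finally, our method says nothing about $T^1$ in positive degrees. It leaves open the classical problem of whether a singular reduced curve can be rigid.

\begin{thebibliography}{DMS23}

\bibitem[Buc80]{Bu}
R.-O. Buchweitz, \emph{On deformations of monomial curves}, S\'eminaire sur les Singularit\'es des Surfaces, Lecture Notes in Math. 777, Springer, 1980, 205--220.

\bibitem[Buc81]{Bu2}
R.-O. Buchweitz, \emph{On Zariski's criterion for equisingularity and non-smoothable monomial curves}, Th\`ese, Paris VII, 1981.

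\bibitem[Cas59]{Ca}
J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[DMS21]{DMS}
H. Dao, S. Maitra and P. Sridhar, \emph{On reflexive and $I$-Ulrich modules over curve singularities}, arXiv preprint, 2021.

\bibitem[ES26]{ES}
D. Eisenbud and F.-O. Schreyer, \emph{Minimal non-Weierstrass semigroups}, arXiv:2603.00780, 2026.

\bibitem[Gre82]{Gr}
G.-M. Greuel, \emph{On deformation of curves and a formula of Deligne}, Algebraic Geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982, 141--168.

\bibitem[Gro66]{EGA}
A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28, 1966.

\bibitem[Lip71]{Li}
J. Lipman, \emph{Stable ideals and Arf rings}, Amer. J. Math. 93 (1971), 649--685.

\bibitem[Mum75]{Mu}
D. Mumford, \emph{Pathologies IV}, Amer. J. Math. 97 (1975), 847--849.

\bibitem[Pin74]{Pi}
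H. C. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20, Soc. Math. France, 1974.

\bibitem[Ste25]{St}
J. Stevens, \emph{Non-smoothable curve singularities}, arXiv:2504.00854, 2025.

\bibitem[Tei06]{Te}
B. Teissier, Appendix to O. Zariski, \emph{The moduli problem for plane branches}, University Lecture Series 39, Amer. Math. Soc., 2006.

\end{thebibliography}

\end{document}
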